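\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{DZthm}{Theorem (Deift--Zhou; Hout--Miyahara--Newland--Yattselev)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ic}{\mathrm i}
\renewcommand{\O}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\hh}{\mathsf h}
\newcommand{\rr}{\mathsf r}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Relaxation in non-integrable Ising chains]{Low-temperature relaxation of the autocorrelation function of the transverse Ising chain without integrability}
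\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the transverse Ising chain anywhere in its ordered phase, perturbed by an arbitrary weak finite-range interaction that respects the spin flip. Such chains are in general not integrable. We prove that at large inverse temperature $\beta$ the low-frequency part of the autocorrelation function equals $m^2\exp(-\frac2{\pi\beta}e^{-\beta\Delta}|t|)$, where $m$ is the spontaneous magnetization and $\Delta$ is the energy of a domain wall. The error is exponentially small up to times exponentially longer than the relaxation time. We also determine all multi-time correlations of the slow part of the order parameter. This proves, for these chains, the relaxation law predicted by Sachdev and Young.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

This paper concerns the 1D transverse Ising model with an additional short-range interaction. Its Hamiltonian is
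\begin{equation}\label{H}
\mathcal H=-\frac12\sum_{l\in\Z}\big(\sigma^x_l\sigma^x_{l+1}+h\sigma^z_l\big)+g\sum_{l\in\Z}\Phi_l .
\end{equation}
Here $\Phi_l$ is the translate of a self-adjoint operator $\Phi_0$ that acts on finitely many sites and is invariant under the spin flip $\sigma^{x,y}\mapsto-\sigma^{x,y}$. Nothing else is assumed about $\Phi_0$. For instance, $\Phi_0=\sigma^y_0\sigma^y_1+\sigma^z_0\sigma^z_1$ gives an XYZ chain in a field, which has no nontrivial local conserved quantities when $h\ne0$ and $g\neq0$ is small \cite{Sh}. Let $\jb{\cdot}_\beta$ be the equilibrium (KMS) state of the infinite chain, which is unique \cite{Ar}, and let $\sigma^x_l(t)=e^{\ic\mathcal Ht}\sigma_l^xe^{-\ic\mathcal Ht}$. The autocorrelation function and its spectral measure $\nu_\beta$ are given by
\[
\chi(t)=\jb{\sigma^x_0(t)\sigma^x_0(0)}_\beta=\int_\R e^{-\ic Et}\,d\nu_\beta(E).
\]
For $g=0$ and $h=1$, McCoy, Perk, and Shrock \cite{MPS} expressed $\chi(t)$ through a Fredholm determinant. The associated Riemann--Hilbert problem was analyzed in \cite{DZ} and, more precisely, in \cite{HMNY}.

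\begin{DZthm}
If $g=0$ and $h=1$, then for some constant $C$, as $t\to\infty$,
\[
\chi(t)=\exp\left[\frac t\pi\int_{-1}^1\ln|\tanh\beta\zeta|\,d\zeta+\frac{\ln^2(\tanh\beta)}{2\pi^2}\ln t+C+\O\big(t^{-1/4}\big)\right].
\]
\end{DZthm}

Exponential decay has also been derived for the XX chain \cite{IIKS,GKS}, for the impenetrable Bose gas \cite{GKMW}, and, by form factor and hydrodynamic arguments, for the Ising chain with $h\ne1$ \cite{GFE,CDDK}. All these works rely on free fermions. Our goal is to show that the exponential relaxation persists when integrability is broken, and to find its rate.

An answer was predicted by Sachdev and Young \cite{SY}. In the ordered phase at low temperature they treated the domain walls, or kinks, as a dilute classical gas. In one dimension a collision of two kinks only exchanges their momenta, so the trajectories should be independent straight lines. This gives
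\begin{equation}\label{SY}
\jb{\sigma^x_l(t)\sigma^x_0(0)}_\beta\simeq m^2\exp\left[-\frac1\pi\int_{-\pi}^\pi e^{-\beta\epsilon(k)}\,|l-t\epsilon'(k)|\,dk\right],
\end{equation}
where $m$ is the ground state magnetization and $\epsilon(k)$ is the energy of a kink. They stressed that \eqref{SY} should not depend on integrability. To our knowledge it has not been proved for any non-integrable chain. The difficulty is that the interacting dynamics must be controlled for a time of order $e^{\beta\Delta}$, $\Delta=\min\epsilon$, during which the kinks do collide. For comparison, the kinetic limit of equilibrium correlations of interacting lattice fermions is obtained in \cite{MNST} in dimensions $d\ge4$ and for short kinetic times.

For $0<h<1$ and small $g$, the ground state and the kink band of \eqref{H} are constructed in Section~\ref{sec:nf}. They do not depend on $\beta$, and they satisfy
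\[
\epsilon(k)=\sqrt{1+h^2-2h\cos k}+\O(g),\qquad m^2=(1-h^2)^{1/4}+\O(g).
\]
The value of $m$ at $g=0$ is that of \cite{Pf}. Our main results are the following.

\begin{theorem}\label{thm1}
For every $0<h<1$ and every $\Phi_0$ there is $g_0>0$ with the following property. If $|g|<g_0$, then there is $c>0$ such that, as $\beta\to\infty$,
\[
\int_{|E|\le1-h}e^{-\ic Et}\,d\nu_\beta(E)=m^2e^{-|t|/t_\beta}+\O\big(e^{-c\beta}\big),\qquad t_\beta:=\frac{\pi\beta}2e^{\beta\Delta},
\]
uniformly for $|t|\le e^{(\Delta+c)\beta}$. In particular, for every $\psi\in L^1(\R)$,
\[
\lim_{\beta\to\infty}\int_\R\psi(s)\chi(st_\beta)\,ds=m^2\int_\R\psi(s)e^{-|s|}\,ds .
\]
\end{theorem}

Thus the central peak of the spectral measure is a Lorentzian whose width depends on $\mathcal H$ only through $\Delta$. The frequencies $|E|>1-h$ carry the remaining weight $1-m^2+o(1)$, which is already present at zero temperature. To remove them from higher correlations, fix a Schwartz function $\phi$ with $\int\phi=1$ whose Fourier transform is supported in $[-(1-h),1-h]$, and put
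\[
\bar\sigma_l(t)=\int_\R\phi(s)\,\sigma^x_l(t+s)\,ds .
\]
This is an average over a time of order one.

\begin{theorem}\label{thm2}
Let $|g|<g_0$ and $n\ge1$. There is $c>0$ such that, as $\beta\to\infty$,
\[
\jb{\bar\sigma_{l_1}(t_1)\cdots\bar\sigma_{l_{2n}}(t_{2n})}_\beta=m^{2n}\exp\left[-\frac1\pi\int_{-\pi}^\pi e^{-\beta\epsilon(k)}D(k)\,dk\right]+\O\big(e^{-c\beta}\big)
\]
uniformly for $|l_j|,|t_j|\le e^{(\Delta+c)\beta}$. Here $D(k)=\sum_{j=1}^n(y_{2j}-y_{2j-1})$, and $y_1\le\dots\le y_{2n}$ are the numbers $l_j-t_j\epsilon'(k)$ in increasing order.
\end{theorem}

Odd correlations vanish by symmetry, and the case $n=1$ is \eqref{SY}. The main term is the correlation function of a classical field $\pm m$ that changes sign across the lines $x=y+t\epsilon'(k)$, where $(y,k)$ runs over a Poisson process of intensity $e^{-\beta\epsilon(k)}dy\,dk/2\pi$. The times need not be ordered, so out-of-time-order correlations are included.

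The assumption $h>0$ is used only to ensure that $\epsilon$ has a unique and nondegenerate minimum. Both theorems also hold for $h=0$ whenever $\epsilon$ has this property, although the interaction of the kinks may then be as strong as their hopping. We do not treat the limit $t\to\infty$ at fixed $\beta$, nor the fields $h\ge1$.

The proof is arranged like a steepest descent analysis. We deform the Hamiltonian into a normal form, construct a global approximation from free kinks, correct it locally where two kinks meet, and show that the remainder has small norm. The physical picture is that of \cite{SY}. The iteration in Section~\ref{sec:nf} is of KAM type. It is closest to the ground state construction of \cite{DS}, and the idea of decoupling only the lowest particle sectors appears in the formal flow equations of \cite{FDU}. Using stationarity to reach long times is familiar from classical kinetic theory \cite{BLLS}.

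\section{Deformations of the Hamiltonian}\label{sec:nf}

We write $\jb d=1+|d|$ and $\Delta_0=1-h$. Constants $C$ never depend on $\beta$. In this section and the next they do not depend on $g$ either, and $|g|$ is assumed small.

\subsection{Kinks as Fermions}

Let $\cF=\bigoplus_p\cF_p$ be the fermionic Fock space over $\ell^2(\Z)$, with vacuum $|0\rangle$. The site $x$ stands for the bond $(x,x+1)$. For $S=\{x_1<\dots<x_p\}$ put $a_S^*=a^*_{x_1}\cdots a^*_{x_p}$ and $\delta_S=a_S^*|0\rangle$. Put $a^*(\psi)=\sum\psi(S)a_S^*$, and let $a_S$, $a(\psi)$ be the adjoints. For a one-particle operator $w$, let $w^{(p)}$ be its additive action on $\cF_p$. If $\|w\|\le1$, let $\Gamma(w)$ be its multiplicative action on $\cF$, so that
\[
\|\Gamma(w)\|\le1,\qquad \Gamma(w)\Gamma(w')=\Gamma(ww'),\qquad\Gamma(w)a^*(\psi)=a^*(w\psi)\Gamma(w)\quad(\psi\in\cF_1).
\]
Convolution operators are identified with their symbols.

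Let $s_l(x)=-1$ for $x<l$ and $s_l(x)=1$ for $x\ge l$. With $\gamma_l=a_l^*+a_l$ and $\gamma_l'=a_l^*-a_l$, the formulas
\[
\sigma_l:=\sigma^x_l=\Gamma(s_l),\qquad\sigma^z_l=\gamma'_{l-1}\gamma_l
\]
represent the spin algebra $\mathcal A$ faithfully, and $\sigma_l\sigma_{l+1}=1-2a_l^*a_l$. Each $\Phi_l$ becomes an even polynomial in the fermions. Let $\cB$ be the $C^*$-algebra generated by $\mathcal A$ and the $a_x$.

An \emph{interaction} is a translation invariant formal sum $A=\sum A(S,T)a_S^*a_T$ with $|S|+|T|$ even, taken modulo constants. Its part with $|S|=p$, $|T|=q$ is denoted by $A_{pq}$ and is said to have type $(p,q)$. We also view $A_{pq}$ as a matrix from $\cF_q$ to $\cF_p$. With $U=S\cup T$ and $1\le\kappa\le3$, set
\[
\|A\|_\kappa=\sum_{\min U=0}|A(S,T)|\,e^{\kappa|U|}\jb{\diam U}^M ,
\]
and let $\|A\|'_\kappa$ be the same sum with an extra factor $|U|$. The integer $M$ is a large absolute constant, fixed in Lemma~\ref{lem:two}.

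Normal ordering a product of monomials with supports $U,U'$ gives at most $2^{|U\cap U'|}$ terms, each supported in $U\cup U'$. At most $|U||U'|$ translates of $U'$ meet $U$. Hence $\|[A,B]\|_\kappa\le2\|A\|'_\kappa\|B\|'_\kappa$. Since $\|B\|'_{\kappa-\delta}\le\|B\|_\kappa/\delta$, we get
\begin{equation}\label{lie}
\|\ad_A^nB\|_{\kappa-\delta}\le\big(2n\|A\|'_\kappa/\delta\big)^n\|B\|_\kappa .
\end{equation}
Let $\cB_\kappa\subset\cB$ be the Banach algebra of sums $\sum a_S^*a_T\big(B_0(S,T)+B_1(S,T)\sigma_0\big)$ with norm $\sum(|B_0|+|B_1|)e^{\kappa|U|}$. Only monomials that straddle the origin fail to commute with $\sigma_0$. So \eqref{lie} holds for $B\in\cB_\kappa$ as well, with a larger constant. As in \cite[Theorem~6.2.4]{BR}, a self-adjoint interaction with $\|A\|_2'<\infty$ therefore generates a group of automorphisms of $\cB$. This group preserves $\mathcal A$, depends continuously on $A$, and is the strong limit of the finite-volume groups.

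For $g=0$ we have $\mathcal H=\frac12\sum(\gamma'_l-h\gamma'_{l-1})\gamma_l$. Since $h<1$, the argument of $1-he^{\ic k}$ is odd, periodic, and analytic. Rotating the $\gamma'_l$ by this phase is the time-one map $\alpha_0$ of a quadratic interaction with exponentially decaying coefficients. It turns $\mathcal H$ into $K^0+W_0$, where
\[
K^0=\sum_{x,y}\epsilon_0(x,y)a_x^*a_y,\qquad\epsilon_0(k)=|1-he^{\ic k}|,\qquad\|W_0\|_3\le C|g| .
\]
Along this flow the image of $\sigma_0$ solves a linear differential equation in $\cB_3$, so $\alpha_0(\sigma_0)\in\cB_3$.

We need two properties of $\epsilon_0$. Expanding $\sqrt{1+h^2-2h\cos k}$ in powers of $\cos k$ shows that
\begin{equation}\label{sign}
\epsilon_0(x,y)\le0\quad(x\ne y),\qquad\sum_y\epsilon_0(x,y)=\Delta_0 .
\end{equation}
Further, $\epsilon_0(k)$ is the length of the vector $(\Delta_0,2\sqrt h\,|\sin\frac k2|)$. The triangle inequality then gives
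\begin{equation}\label{sub}
\epsilon_0(k_1)+\dots+\epsilon_0(k_p)>\epsilon_0(k_1+\dots+k_p),\qquad p\ge2 .
\end{equation}

\subsection{Functions of Few-Particle Hamiltonians}

For $S=\{x_i\}$ and $T=\{y_i\}$ of size $p\le4$, both in increasing order, put $d(S,T)=\max|x_i-y_i|$. For a matrix $A$ on $\cF_p$, let $[A]_j$ be the supremum of all row sums and column sums of $|A(S,T)|\jb{d(S,T)}^j$. This norm is submultiplicative.

\begin{lemma}\label{lem:schur}
Let $j\ge3$, and let $A,A'$ be self-adjoint with $[A]_j,[A']_j\le C$. Then $[e^{\ic tA}]_j\le C\jb t^{r_j}$, where $r_j$ depends only on $j$. For $\eta\in C_c^\infty(\R)$ we have $[\eta(A)]_j\le C_\eta$ and $[\eta(A)-\eta(A')]_j\le C_\eta[A-A']_j$.
\end{lemma}

\begin{proof}
By Duhamel's formula, $\ad^j_{x_i}e^{\ic tA}$ is a finite sum of $n$-fold integrals, $n\le j$, of products of $n+1$ exponentials $e^{\ic sA}$ and $n$ factors $\ad_{x_i}^{j'}A$ with $j'\le j$. Operator norms give $\|\ad^3_{x_i}e^{\ic tA}\|\le C\jb t^3$. As $\jb d^{-6}$ is summable over $\Z^4$, the Cauchy--Schwarz inequality yields $[e^{\ic tA}]_0\le C\jb t^3$. Estimating the same expansion in $[\cdot]_0$ proves the first claim. The others follow from Fourier inversion and Duhamel's formula.
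\end{proof}

\subsection{Normal Form}

Fix real $\vartheta,\eta_*\in C_c^\infty(\R)$ with $\vartheta+\eta_*=1$ on $[0,5]$, $\operatorname{supp}\vartheta\subset(-\infty,\frac72\Delta_0]$, and $\operatorname{supp}\eta_*\subset[3\Delta_0,\infty)$.

\begin{proposition}\label{prop:nf}
There is an automorphism $\alpha$ of $\cB$ that preserves $\mathcal A$, commutes with translations, and carries the dynamics of $\mathcal H$ to that of $K=K_1+K_2+K_3$, where
\begin{equation}\label{K}
\begin{gathered}
K_1=\sum\epsilon(x,y)a_x^*a_y,\qquad K_2=\sum_{|S|=|T|=2}V(S,T)a_S^*a_T,\\
K_3=R+Y\eta_*(\hh)+\big(Y\eta_*(\hh)\big)^*,\qquad\hh:=\epsilon^{(2)}+V .
\end{gathered}
\end{equation}
Here $R$ contains only types $(p,q)$ with $p,q\ge3$, and $Y$ only types $(p,2)$ with $p\ge4$. The product $Y\eta_*(\hh)$ is a product of matrices. The norms $\|\cdot\|'_2$ of $K_1-K^0$, $K_2$, $R$, and $Y$ are at most $C|g|$. Moreover, $\alpha(\sigma_0)=\alpha_0(\sigma_0)+\O(g)$ in $\cB_2$, and it is an absolutely convergent combination of the operators $a_S^*a_T\sigma_0$ with $|S|+|T|$ even.
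\end{proposition}

\begin{proof}
Write $K[\mathbf d]$ for the interaction \eqref{K} built from the data $\mathbf d=(K_1-K^0,K_2,R,Y)$. Consider $K[\mathbf d]+W$ with $W=W^*$, where $\|\mathbf d\|'_\kappa\le\varepsilon$, $\|W\|_\kappa\le\varepsilon_j\le\varepsilon$, and $\varepsilon$ is small. For $q\le2$ and $p\ge q+2$ we solve
\begin{equation}\label{hom}
\begin{gathered}
\epsilon_0^{(p)}X_{p0}=W_{p0},\qquad\epsilon_0^{(p)}X_{p1}-X_{p1}\epsilon_0=W_{p1},\\
\epsilon_0^{(p)}X_{p2}-X_{p2}\hh=W_{p2}\vartheta(\hh).
\end{gathered}
\end{equation}
By \eqref{sign}, $e^{-u\epsilon_0}$ is $e^{-u\Delta_0}$ times the transition matrix of a compound Poisson walk whose jumps have exponential tails. The total distance traveled by $p$ independent such walks has $M$-th moment at most $C\jb{up}^M$, and it bounds the growth of the diameter. So left multiplication by $e^{-u\epsilon_0^{(p)}}$ multiplies the norm of a matrix of type $(p,q)$, $q\le2$, by at most $C\jb{up}^Me^{-up\Delta_0}$. Right multiplication by a translation invariant matrix $A$ multiplies it by at most $C[A]_M$. Lemma~\ref{lem:schur} gives $[\vartheta(\hh)e^{u\hh}]_M\le C\jb u^Ce^{7u\Delta_0/2}$ and $[e^{u\epsilon_0}]_M\le C\jb u^Ce^{2u}$ for $u\ge0$. Hence the integrals over $u>0$ of
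\[
e^{-u\epsilon_0^{(p)}}W_{p0},\qquad e^{-u\epsilon_0^{(p)}}W_{p1}e^{u\epsilon_0}\quad(p\Delta_0\ge3),\qquad e^{-u\epsilon_0^{(p)}}W_{p2}\vartheta(\hh)e^{u\hh}
\]
solve \eqref{hom}, and $\|X_{pq}\|_\kappa\le C\|W_{pq}\|_\kappa/p$. For the finitely many remaining types $(p,1)$, equation \eqref{hom} is solved in Fourier variables by dividing by the difference of the two sides of \eqref{sub}. This difference is smooth and positive, so the same bound holds. Thus $X=\sum(X_{pq}-X_{pq}^*)$ satisfies $\|X\|'_\kappa\le C\varepsilon_j$.

Let $\mathbf d^+=\mathbf d+\big(W_{11},W_{22},\sum_{p,q\ge3}W_{pq},\sum_{p\ge4}W_{p2}\big)$. By \eqref{hom}, the difference
\[
K[\mathbf d]+W+[X,K^0]-K[\mathbf d^+]
\]
is the sum of $Y^+\big(\eta_*(\hh)-\eta_*(\hh^+)\big)-\sum_pX_{p2}\big(\hh-\epsilon_0^{(2)}\big)$ and its adjoint. Its norm is at most $C\varepsilon\varepsilon_j$ by Lemma~\ref{lem:schur}. The commutator $[X,K[\mathbf d]-K^0]$ obeys the same bound. The remaining terms of the Lie series are estimated by \eqref{lie}. If $\varepsilon_j/\delta$ is small, we obtain
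\[
e^{\ad_X}(K[\mathbf d]+W)=K[\mathbf d^+]+W^+,\qquad\|W^+\|_{\kappa-\delta}\le C\varepsilon_j(\varepsilon+\varepsilon_j/\delta),
\]
and $\|\mathbf d^+-\mathbf d\|'_{\kappa-\delta}\le\varepsilon_j/\delta$.

Start from $\mathbf d=0$, $W=W_0$, $\kappa=3$, and $\varepsilon_0=C|g|$. Take $\delta=2^{-j-1}$ at step $j$. For small $g$ the induction closes with $\varepsilon_j=4^{-j}\varepsilon_0$ and $\varepsilon=4\varepsilon_0$, and $\kappa$ stays above $2$. The automorphisms $e^{\ad_{X_j}}\cdots e^{\ad_{X_0}}\alpha_0$ converge on local elements in the norm of $\cB_2$, because $\sum2^j\varepsilon_j\le2\varepsilon_0$. Their inverses converge in $\cB$, because $\|e^{-\ad_{X_j}}A-A\|\le C_A\varepsilon_j$ for local $A$. The limit is $\alpha$. The last claim holds because all generators are even.
\end{proof}

Every monomial of $K-K^0$ contains both a creation and an annihilation operator. Hence $K|0\rangle=0$ and $K\ge(\Delta_0-C|g|)N$ on $\cF$, where $N$ is the particle number. So $\langle0|\alpha(\cdot)|0\rangle$ is a ground state of $\mathcal H$, and its magnetization is
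\[
m:=\langle0|\alpha(\sigma_0)|0\rangle .
\]
The odd part of $\cF$ consists of states with opposite magnetizations at $\pm\infty$. Its subspace $\cF_1$ is invariant, and $K$ acts on it as $\epsilon(k)$. This is the kink band, and $\Delta=\min\epsilon$ is the lowest energy in the odd part. Since $\|\epsilon-\epsilon_0\|_{C^M}\le C|g|$ and $h>0$, the minimum is attained at a single point $k_0$, where $\epsilon''(k_0)>0$.

\section{Estimates in the Equilibrium State}

Let $K_\Lambda$ be the sum of the monomials of $K$ supported in a finite interval $\Lambda$. Let $\omega_\Lambda$ be its Gibbs state with respect to a tracial state on $\cB$, and let $\omega$ be a weak-$*$ limit of $\omega_\Lambda$ along a sequence $\Lambda\uparrow\Z$. By \cite[Proposition~5.3.25]{BR}, $\omega$ is a KMS state for the dynamics $\tau_t$ of $K$. By uniqueness, $\omega(\alpha(A))=\jb A_\beta$ for $A\in\mathcal A$.

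We work in the GNS representation of $\omega$. Let $\Omega$ be the cyclic vector, $J$ the modular conjugation, and $\cL$ the Liouvillian, so that $\tau_t(A)\Omega=e^{\ic t\cL}A\Omega$. The KMS condition reads $e^{-\beta\cL/2}A\Omega=JA^*\Omega$. It implies
\begin{equation}\label{kms}
\|\mathbf 1(\cL\le-E)A\Omega\|\le e^{-\beta E/2}\|A\| .
\end{equation}

\subsection{Clusters of Kinks}

Put $\mu_p=e^{-(p-1/10)\beta\Delta/2}$.

\begin{lemma}\label{lem:apriori}
The following bounds hold uniformly in the positions.
\begin{enumerate}
\item[(a)] $\|a_T\Omega\|\le C\mu_p$ if $|T|\ge p$ and $p\le3$. Also, $\|a_x\Omega\|\le C_Ee^{-\beta E/2}$ for every $E<\Delta$, with $C_E$ depending on $\Delta-E$.
\item[(b)] If $|T|=2$ and $\eta\in C_c^\infty(\R)$ is real and supported in $[E,\infty)$, then $\|a(\eta(\hh)\delta_T)\Omega\|\le C_\eta(e^{-\beta E/2}+\mu_3)$.
\item[(c)] If $|S|=|T|=2$, then $\|a_Sa_T\Omega\|\le C\big(\mu_4+\mu_3/\jb{\dist(S,T)}\big)$.
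\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be $\epsilon^{(p)}$ or $\hh$, and put $\cR(\psi)=\cL a(\psi)\Omega+a(A\psi)\Omega$. Differentiating $e^{-\ic t\cL}a(e^{\ic tA}\psi)\Omega$ gives
\[
\big\|a(e^{\ic tA}\psi)\Omega-e^{\ic t\cL}a(\psi)\Omega\big\|\le\Big|\int_0^t\|\cR(e^{\ic sA}\psi)\|\,ds\Big| .
\]
Integrate against the Fourier transform of a real $\eta$ supported in $[E,\infty)$. The two vectors on the left become $a(\eta(A)\psi)\Omega$ and $\eta(-\cL)a(\psi)\Omega$. By \eqref{kms} and Lemma~\ref{lem:schur},
\begin{equation}\label{boot}
\|a(\eta(A)\delta_T)\Omega\|\le C_\eta\Big(e^{-\beta E/2}+\sup_{T'}\frac{\|\cR(\delta_{T'})\|}{\jb{d(T,T')}^3}\Big).
\end{equation}
For $A=\epsilon^{(p)}$ we take $\eta$ independent of $g$, equal to $1$ on the spectrum, and supported in $[(p-\frac1{20})\Delta_0,\infty)$. The left side is then $\|a_T\Omega\|$, the exponential is at most $\mu_p$, and $\cR(\delta_T)=[K_2+K_3,a_T]\Omega$.

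The commutator of a monomial $a^*_{S'}a_{T'}$ with $a_T$ is a sum, over nonempty $Q\subset S'\cap T$, of the terms
\begin{equation}\label{contr}
\pm a^*_{S'\setminus Q}\,a_{T\setminus Q}\,a_{T'} .
\end{equation}
Let $u_p=\sup_{|T|=p}\|a_T\Omega\|$ and $u_*=\sup_{|T|=2}\|a(\eta_*(\hh)\delta_T)\Omega\|$. The terms coming from $K_2$ have at least $\max(|T|,2)$ annihilators. The terms coming from $K_3$ end with three annihilators or, after regrouping as in \eqref{K}, with a factor $a(\eta_*(\hh)\delta_{T''})$. So they contribute at most $C|g|(u_3+u_*)$.

All monomials of $K_2+K_3$ have $|T'|\ge2$. Hence \eqref{boot} gives $u_2\le C\mu_2+C|g|u_2$, that is, $u_2\le C\mu_2$. For $p=1$ we have $\|\cR(\delta_x)\|\le Cu_2$, and we may use any $E<\Delta$. This proves (a) for $p\le2$.

For $A=\hh$, the terms of $K_2$ with $Q=T$ cancel $a(V\delta_T)$, so $\|\cR(\delta_T)\|\le C|g|(u_3+u_*)$. The same bound holds for $A=\epsilon^{(3)}$. Applying \eqref{boot} in both cases gives
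\[
u_3+u_*\le C\mu_3+C|g|(u_3+u_*).
\]
This proves the rest of (a), and then (b).

For $|T|=4$, let $d_T$ be the least diameter of a three-point subset of $T$. Put $\mu(T)=\mu_4+\mu_3/\jb{d_T}$ and $u=\sup_T\|a_T\Omega\|/\mu(T)$, which is finite. Moving each point of $T$ by at most $d$ changes $\mu(T)$ by a factor at most $1+2d$. If $|Q|\le2$ in \eqref{contr}, the term contains four annihilators, at points obtained from $T$ by moves of length at most $\diam(S'\cup T')$. If $|Q|\ge3$, the monomial belongs to $K_3$ and $\diam S'\ge d_T$. The terms of this second kind contribute at most $C|g|\mu_3/\jb{d_T}$. Therefore $\|\cR(\delta_T)\|\le C|g|(1+u)\mu(T)$, and \eqref{boot} gives $u\le C+C|g|(1+u)$. So $u\le C$. This implies (c), since $d_{S\cup T}\ge\dist(S,T)$ for disjoint pairs.
\end{proof}

\subsection{The Slow Part of the Spin}

Let $\Pi=\mathbf 1(|\cL|\le\Delta_0)$.

\begin{lemma}\label{lem:slow}
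The norms of $\cL\sigma_l\Omega$, $\Pi\alpha(\sigma_l)\Omega-m\sigma_l\Omega$, and $\beta^{-1}(\sigma_l\Omega-J\sigma_l\Omega)$ are at most $C\mu_1$.
\end{lemma}

\begin{proof}
The commutator $[K,\sigma_l]$ is $\sigma_l$ times an absolutely convergent sum of monomials, each containing an annihilator. This gives the first bound. The spectral measure $\nu$ of $\sigma_l\Omega$ satisfies $d\nu(-E)=e^{-\beta E}d\nu(E)$. Hence
\[
\|\sigma_l\Omega-J\sigma_l\Omega\|^2=2\int_{E>0}(1-e^{-\beta E/2})^2d\nu\le\tfrac12\beta^2\|\cL\sigma_l\Omega\|^2,
\]
which gives the third bound.

Now expand $\alpha(\sigma_l)$ in the operators $a_S^*a_T\sigma_l$. The coefficient of $\sigma_l$ is $m$, and $\|(1-\Pi)\sigma_l\Omega\|\le C\mu_1$. The terms with $T\ne\emptyset$ contribute $\O(\mu_1)$. It remains to bound $y=\sup\|\Pi a_S^*\sigma_l\Omega\|$, taken over nonempty $S$ of even size.

Let $\bar\epsilon=\epsilon_0(0,0)$. By \eqref{sign}, $[K,a_S^*]-\bar\epsilon|S|a_S^*$ consists of two parts. The first is a combination of operators $a^*_{S'}$, with $S'$ nonempty and even, of total coefficient at most $|S|(\bar\epsilon-\Delta_0+C|g|)$. The second is a combination of monomials containing an annihilator, of total coefficient at most $C|S|$. We have
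\[
\cL a_S^*\sigma_l\Omega=[K,a_S^*]\sigma_l\Omega+a_S^*\cL\sigma_l\Omega,\qquad\|\Pi\cL\|\le\Delta_0 .
\]
Apply $\Pi$ and divide by $|S|\ge2$. This gives $\bar\epsilon y\le\frac12\Delta_0y+(\bar\epsilon-\Delta_0+C|g|)y+C\mu_1$, and so $y\le C\mu_1$.
\end{proof}

\section{Global Approximation by Free Kinks}

From now on $g$ is fixed. For a small $\theta>0$ put
\[
L=e^{\beta(\Delta+\theta)},\qquad\ell=e^{\beta(\Delta-\theta)},\qquad P=L/\ell,\qquad\varrho(x)=(1+|x|/L)^{-2}.
\]
We write $A\lesssim B$ if $A\le CP^{C'}B$ with $C'$ independent of $\theta$ and $\beta$. We write $A\approx B$ if $A-B=\O(e^{-c\beta})$ for some $c>0$. A bound $|A-B|\lesssim e^{-c\beta}$ with $c$ independent of $\theta$ implies $A\approx B$ once $\theta$ is small, and we choose $\theta$ accordingly. The positions $l$, $l_j$ and all times are at most $L$ in absolute value.

\subsection{Free Evolution of a Smoothed String}

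Let $F$ increase from $-1$ to $1$, with $F'(x)=\int\varphi(u)e^{\ic ux}du$ for some $\varphi\in C_c^\infty(\R)$. Let $f$ be multiplication by $F((x-l)/\ell)$, and put
\[
w_{l,t}=e^{\ic t\epsilon}fe^{-\ic t\epsilon}.
\]
This is a self-adjoint contraction. Our approximation to $\tau_t(\sigma_l)$ is $\Gamma(w_{l,t})$. The symbol $b(x,k)=\sum_yw_{l,t}(x,y)e^{\ic k(y-x)}$ equals
\begin{equation}\label{symb}
b(x,k)=\mathrm{p.v.}\int\varphi(u)\exp\Big[\ic u\frac{x-l}\ell+\ic t\big(\epsilon(k+u/\ell)-\epsilon(k)\big)\Big]\frac{du}{\ic u},
\end{equation}
which makes sense for real $x$. Below, $\|b(x)\|$ is the $C^{M-10}$ norm in $k$.

\begin{lemma}\label{lem:symb}
We have
\begin{gather*}
\|b(x)-s_0(x)\|\lesssim\varrho(x),\qquad\|\partial_xb(x)\|+\|\partial_tb(x)\|\lesssim\varrho(x)/L,\\
\big|b(x,k)-F\big((x-l+t\epsilon'(k))/\ell\big)\big|\lesssim\varrho(x)/L .
\end{gather*}
\end{lemma}

\begin{proof}
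Differentiating \eqref{symb} in $x$ or $t$ replaces $1/(\ic u)$ by $1/\ell$ times a bounded smooth function. Apart from $ux/\ell$, the phase has derivatives $\O(P)$ in $u$ and $k$. Each integration by parts against $e^{\ic ux/\ell}$ therefore gains a factor $L/|x|$. This gives the second bound, even with $\varrho^2$ in place of $\varrho$. Since $b\to\pm1$ as $x\to\pm\infty$, the first bound follows by integration in $x$. Finally, replacing $\epsilon(k+u/\ell)-\epsilon(k)$ by $u\epsilon'(k)/\ell$ changes the phase and its $u$-derivatives by $\O(L/\ell^2)=\O(P^2/L)$. The same argument then gives the third bound.
\end{proof}

In particular, $w=w_{l,t}$ satisfies
\begin{equation}\label{wker}
|w(x,y)-s_0(x)\delta_{xy}|\lesssim\varrho(x)\jb{x-y}^{-6}.
\end{equation}
If $\sum|v(x,y)|<\infty$, then $\Gamma(1+v)=\sum\det\big(v(x,y)\big)_{x\in S,y\in T}\,a_S^*a_T$ converges in every $\cB_\kappa$. Hence $\Gamma(w)=\sigma_0\Gamma(s_0w)\in\cB_\kappa$. Along a path of such contractions,
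\begin{equation}\label{dGamma}
\partial_s\Gamma(w_s)=\sum_{x,y}\dot w_s(x,y)\,a_x^*\Gamma(w_s)a_y .
\end{equation}

\subsection{Expectation of a Product of Strings}

\begin{proposition}\label{prop:static}
Let $w_j=w_{l_j,t_j}$. Then
\[
\omega\big(\Gamma(w_1)\cdots\Gamma(w_{2n})\big)\approx\exp\Big[-\frac1\pi\int_{-\pi}^\pi e^{-\beta\epsilon(k)}D(k)\,dk\Big].
\]
\end{proposition}

\begin{proof}
Write $w_1\cdots w_{2n}=1+v$. By \eqref{wker} and $s_0^{2n}=1$, the $x$-th row and the $x$-th column of $v$ have $\ell^1$ norm $\lesssim\varrho(x)$. Let $I=\{|x|\le Le^{\beta\Delta/4}\}$, and let $v_I$ be the compression of $v$ to $I$. Then $1+v_I$ is a contraction and $\sum|v-v_I|\lesssim Le^{-\beta\Delta/4}$. Use \eqref{dGamma} on the segment from $1+v_I$ to $1+v$. Since $\mu_1^2Le^{-\beta\Delta/4}\lesssim e^{-3\beta\Delta/20}$, we get $\omega(\Gamma(1+v))\approx\omega(\Gamma(1+v_I))$.

We next compare $\omega$ with a free state on $I$. Let $K'_\Lambda$ consist of the monomials of $K_1$ inside $I$ and the monomials of $K$ inside $\Lambda\setminus I$. On the fermions in $I$, its Gibbs state $\omega'_\Lambda$ is quasi-free with density matrix
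\[
\gamma=(1+e^{\beta\epsilon_I})^{-1}\le e^{-\beta\Delta},
\]
where $\epsilon_I\ge\Delta$ is the compression of $\epsilon$. The two relative entropies of $\omega_\Lambda$ and $\omega'_\Lambda$ add up to $\beta(\omega'_\Lambda-\omega_\Lambda)(K_\Lambda-K'_\Lambda)$. The difference $K_\Lambda-K'_\Lambda$ consists of the monomials of $K_2+K_3$ inside $I$, of total coefficient $\O(|I|)$, and of the monomials that meet both $I$ and its complement, of total coefficient $\O(1)$. Let $\Lambda\uparrow\Z$. Using Lemma~\ref{lem:apriori}(a) for $\omega$ and the bound on $\gamma$ for $\omega'_\Lambda$, we see that the entropies are asymptotically at most
\[
C\beta\big(|I|\mu_2^2+e^{-\beta\Delta/2}\big)\approx0 .
\]
By Pinsker's inequality, $\omega(\Gamma(1+v_I))\approx\det(1+\gamma v_I)$.

Since $\|v_I\|\le2$, we have
\[
\ln\det(1+\gamma v_I)=\Tr(e^{-\beta\epsilon_I}v_I)+\O(|I|e^{-2\beta\Delta}).
\]
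The hopping terms of $\epsilon$ between $I$ and its complement have trace norm $\O(1)$. By Duhamel's formula, replacing $e^{-\beta\epsilon_I}$ by $e^{-\beta\epsilon}$ therefore costs $\O(\beta e^{-\beta\Delta})$. Replacing $v_I$ by $v$ costs at most $e^{-\beta\Delta}\sum|v-v_I|\approx0$.

The symbol of a product $ww'$ is $\sum_yw(x,y)e^{\ic k(y-x)}b'(y,k)$, where $b'$ is the symbol of $w'$. By induction, Lemma~\ref{lem:symb}, and \eqref{wker}, the symbol of $1+v$ differs from $\prod_jF((x-y_j)/\ell)$ by $\lesssim\varrho(x)/L$. Replacing $F$ by the sign function changes the sum over $x$ by $\O(\ell)$, and $\ell e^{-\beta\Delta}\approx0$. Thus
\begin{align*}
\Tr(e^{-\beta\epsilon}v)&\approx\int_{-\pi}^\pi\frac{dk}{2\pi}e^{-\beta\epsilon(k)}\sum_x\Big(\prod_j\operatorname{sgn}(x-y_j)-1\Big)\\
&\approx-\frac1\pi\int_{-\pi}^\pi e^{-\beta\epsilon(k)}D(k)\,dk.\qedhere
\end{align*}
\end{proof}

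\section{Local Correction for Two-Kink Collisions}

The operator $\Gamma(w_{l,t})$ solves the Heisenberg equation of $K_1$. The term $K_2$ cannot be treated as an error: it acts on pairs of density about $e^{-2\beta\Delta}$ throughout a space-time region of area $L^2$. We remove it by a correction supported where two kinks are close.

\subsection{The Translation Invariant Model Problem}

Call a translation invariant matrix $c$ on $\cF_2$ \emph{local} if
\[
|c|:=\sum_{\min S=0}\sum_T|c(S,T)|\jb{\diam(S\cup T)}^3<\infty .
\]
The matrix $V$ is local. For translation invariant $A$ we have $|Ac|+|cA|\le C[A]_3|c|$. A symmetric function $B(k_1,k_2)$ acts on $\cF_2$ as a Fourier multiplier. The next lemma is the quantum form of the statement that a collision of two slow kinks preserves $B$.

\begin{lemma}\label{lem:two}
Let $M$ be a sufficiently large absolute constant. There are $\delta\in(0,\Delta/2)$, a real $\eta\in C_c^\infty(\R)$ supported in $[2\Delta+\delta,\infty)$, and linear maps $B\mapsto c[B]$ and $B\mapsto\rr[B]$ such that $|c[B]|+|\rr[B]|\le C\|B\|_{C^{M-10}}$ and
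\begin{equation}\label{model}
[V,B]+[\hh,c[B]]=\eta(\hh)\,\rr[B]\,\eta(\hh).
\end{equation}
\end{lemma}

\begin{proof}
Near $(k_0,k_0)$ write $k_{1,2}=k_0+\xi\pm u$. The functions $B$ and $E=\epsilon(k_1)+\epsilon(k_2)$ are even in $u$. Following Whitney \cite{Wh}, note that on even functions $\frac1{2u}\partial_uB=\frac12\int_0^1(\partial_u^2B)(\xi,su)\,ds$, which is again even. So $B$ and $E$ are $C^r$ functions of $(\xi,y)$, where $y=u^2\ge0$ and $r=\lfloor M/2\rfloor-5$. Extend them to $y<0$ by a linear extension operator that is bounded on $C^r$.

At the origin, $\partial_yE=\epsilon''(k_0)>0$. Hence the total momentum $\mathsf p=k_1+k_2$ and the energy $E$ are local coordinates. Express $B$ in these coordinates and multiply by a fixed cutoff. The minimum of $\epsilon$ is unique, so for small $\delta$ we obtain a compactly supported function $G$, linear in $B$, such that $\|G\|_{C^r}\le C\|B\|_{C^{M-10}}$ and
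\[
G(k_1+k_2,E)=B(k_1,k_2)\qquad\text{whenever }E\le2\Delta+3\delta .
\]

Take $\eta=1$ on $[2\Delta+2\delta,5]$. The multiplier $B'=B-G(\mathsf p,\epsilon^{(2)})$ then satisfies $B'=\eta(\epsilon^{(2)})B'\eta(\epsilon^{(2)})$. Since $\mathsf p$ commutes with $\hh$, we may set
\[
c[B]=G(\mathsf p,\hh)+\eta(\hh)B'\eta(\hh)-B,\qquad\rr[B]=[V,B'] .
\]
Both $B$ and $B'$ commute with $\epsilon^{(2)}$, so \eqref{model} holds.

The formula for $c[B]$ gives $0$ when $\hh$ is replaced by $\epsilon^{(2)}$. By Lemma~\ref{lem:schur},
\[
\big|e^{\ic t\hh}-e^{\ic t\epsilon^{(2)}}\big|=\Big|\int_0^te^{\ic s\hh}Ve^{\ic(t-s)\epsilon^{(2)}}ds\Big|\le C\jb t^{2r_3+1},
\]
and $[e^{\ic n\mathsf p}]_3=\jb n^3$. Fourier expansion of $G$ and $\eta$ now gives the bound on $|c[B]|$, provided that $r$ is large compared with $r_3$. The bound on $|\rr[B]|$ follows from $[B']_3\le C\|B'\|_{C^r}$.
\end{proof}

\subsection{Gluing the Model Solutions}

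Fix $l$ and $t$. For $s$ between $0$ and $t$, let $w=w_{l,t-s}$, with symbol $b$, and let $\Gamma_2(w)$ be the restriction of $\Gamma(w)$ to $\cF_2$. Put
\[
B_x=b(x,k_1)b(x,k_2)-1,\quad c_s(S,T)=c[B_{\min S}](S,T),\quad\rr_s(S,T)=\rr[B_{\min S}](S,T).
\]
Write $|A|_1=\sum_{S,T}|A(S,T)|$.

\begin{lemma}\label{lem:glue}
We have $|c_s|_1+|\rr_s|_1\lesssim L$, $|\dot c_s|_1\lesssim1$, and
\[
\big|[V,\Gamma_2(w)]+[\hh,c_s]-\eta(\hh)\rr_s\eta(\hh)\big|_1\lesssim1 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:symb}, $\sum_x\|B_x\|\lesssim L$ and $\sum_x\|\partial_sB_x\|\lesssim1$. This gives the first two bounds. The same lemma gives
\begin{equation}\label{shift}
\sum_x\big(\|b(x+d)-b(x)\|+\|B_{x+d}-B_x\|\big)\lesssim|d| .
\end{equation}
In the $(S,T)$ entry of the last expression, replace every base point of $b$ or $B$ by $x=\min S$. The result vanishes by \eqref{model}. It remains to estimate the cost of the replacement.

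Nothing changes in $c_s\hh$. In $\hh c_s$ and $\eta(\hh)\rr_s\eta(\hh)$, the shift $d$ is produced by the left factor. The entries of that factor with a given shift have column sums $\O(\jb d^{-3})$. By \eqref{shift}, the cost is $\lesssim\sum_d|d|\jb d^{-3}$. In $V\Gamma_2(w)$ and $\Gamma_2(w)V$, the shift is at most the diameter of the entry of $V$ plus the distances of the two entries of $w$ from the diagonal. Sum over translations by \eqref{shift}, and over the relative positions by $|V|<\infty$ and the smoothness of $b$ in $k$. This cost is also $\lesssim1$.
\end{proof}

\section{Small Norm Problem}

We measure errors in the non-commutative $L^1$ norm
\[
\|A\|_*=\sup\big\{|\langle A'\Omega,A\Omega\rangle|:\ A'\text{ in the commutant of }\cB,\ \|A'\|\le1\big\}.
\]
It is invariant under $\tau_t$, it is at most $\|A\Omega\|$, and it satisfies
\begin{equation}\label{star}
\|A_1^*QA_2\|_*\le\|Q\|\,\|A_1\Omega\|\,\|A_2\Omega\| .
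\end{equation}

\subsection{Equation for the Corrected String}

With $w=w_{l,t-s}$ as above, set
\[
\cN(c)=\sum_{|S|=|T|=2}c(S,T)\,a_S^*\Gamma(w)a_T,\qquad Z_s=\Gamma(w)+\cN(c_s).
\]
The map $s\mapsto Z_s$ is continuously differentiable in $\cB_2$, so
\begin{equation}\label{duh}
\tau_t(Z_t)-Z_0=\int_0^t\tau_s\big(\dot Z_s+\ic[K,Z_s]\big)\,ds .
\end{equation}
Moving operators through $\Gamma(w)$ gives $\partial_s\Gamma(w)+\ic[K_1,\Gamma(w)]=0$ and $[K_2,\Gamma(w)]=\cN([V,\Gamma_2(w)])$. By the Leibniz rule,
\begin{equation}\label{split}
\dot Z_s+\ic[K,Z_s]=\ic(I_0+I_1+I_2+I_3),
\end{equation}
where
\begin{align*}
I_0&=\cN\big([V,\Gamma_2(w)]+[\hh,c_s]-\ic\dot c_s\big),\qquad I_1=[K_3,\Gamma(w)],\\
I_2&=\sum c_s(S,T)\Big(\big\{[K,a_S^*]-a^*(\hh\delta_S)\big\}\Gamma(w)a_T+a_S^*\Gamma(w)\big\{[K,a_T]+a(\hh\delta_T)\big\}\Big),\\
I_3&=\sum c_s(S,T)\,a_S^*[K_2+K_3,\Gamma(w)]a_T .
\end{align*}

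\subsection{Estimates of the Four Terms}

For $I_0$ we use Lemma~\ref{lem:glue} and the identity
\[
\cN\big(\eta(\hh)\rr_s\eta(\hh)\big)=\sum\rr_s(S,T)\,a^*(\eta(\hh)\delta_S)\,\Gamma(w)\,a(\eta(\hh)\delta_T).
\]
Since $\delta<\Delta/2$, the bound \eqref{star} and Lemma~\ref{lem:apriori}(a),(b) give
\begin{equation}\label{I0}
\|I_0\|_*\lesssim\mu_2^2+Le^{-\beta(2\Delta+\delta)} .
\end{equation}

For $I_1$ and $I_3$ we claim that, for $j=2,3$,
\begin{equation}\label{rep}
[K_j,\Gamma(w)]=\sum_i\lambda_i\,a^*_{S_i}Q_i\,a_{T_i},\qquad\sum_i|\lambda_i|\lesssim L,\qquad\sup_y\sum_{i:\,y\in S_i\cup T_i}|\lambda_i|\lesssim1 .
\end{equation}
Here $\|Q_i\|\le1$, the sets $S_i,T_i$ have two or three elements, and for $j=3$ at least one of them has three.

To prove this, take a monomial $a_S^*a_T$ of $K_j$ with support $U$, and let $\varsigma=s_0(\min U)$. Since $\varsigma^{|S|}=\varsigma^{|T|}$,
\[
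[a_S^*a_T,\Gamma(w)]=a_S^*\Gamma(w)\Big(\prod_{y\in T}a(w\delta_y)-\varsigma^{|T|}a_T\Big)-\Big(\prod_{x\in S}a^*(w\delta_x)-\varsigma^{|S|}a_S^*\Big)\Gamma(w)a_T,
\]
with the products ordered as in $a_T$ and $a_S^*$. Telescoping gives $|S|+|T|$ terms. Each contains one vector $(w-\varsigma)\delta_z$ with $z\in U$, while all the other vectors have $\ell^2$ norm at most one. By \eqref{wker}, the $\ell^1$ norm of $(w-\varsigma)\delta_z$ is $\lesssim\varrho(z)+\mathbf 1(s_0(z)\ne\varsigma)$. Summed over the translates of the monomial, this is $\lesssim L+\diam U$. Expand the outermost $\min(3,|S|)$ creators and $\min(3,|T|)$ annihilators in the basis $\delta_x$, and put the other factors, normalized, into $Q_i$. At most six vectors are expanded, and their entries are $\lesssim\jb{x-y}^{-6}$. Summing over the monomials of $K_j$ gives \eqref{rep}.

From \eqref{rep}, \eqref{star}, and Lemma~\ref{lem:apriori}(a) we get $\|I_1\|_*\lesssim L\mu_2\mu_3$. By Lemma~\ref{lem:apriori}(c), the term of $I_3$ with indices $S,T,i$ has norm at most
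\[
C|c_s(S,T)||\lambda_i|\big(\mu_4^2+\mu_3^2\jb{\dist(S,S_i)}^{-2}+\mu_3^2\jb{\dist(T,T_i)}^{-2}\big).
\]
The two bounds in \eqref{rep} then give $\|I_3\|_*\lesssim L^2\mu_4^2+L\mu_3^2$.

Finally, consider $I_2$. The first brace is a combination of monomials $a^*_{S'}a_{T'}$ of bounded total coefficient. Each has $|S'|\ge2$, and either $|S'|\ge3$ or $T'\ne\emptyset$, because the terms with $|S'|=2$ and $T'=\emptyset$ add up to $a^*(\hh\delta_S)$ and have been subtracted. If $T'\ne\emptyset$, move one annihilator through $\Gamma(w)$, which costs a factor $\lesssim1$. In both cases there are three operators on one side and two on the other. The second brace is the adjoint case. Hence $\|I_2\|_*\lesssim L\mu_2\mu_3$.

\begin{proposition}\label{prop:dyn}
We have $\tau_t(\sigma_l)\Omega\approx\Gamma(w_{l,t})\Omega$.
\end{proposition}

\begin{proof}
By \eqref{duh}, \eqref{split}, \eqref{I0}, and the bounds on $I_1,I_2,I_3$,
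\[
\|\tau_t(Z_t)-Z_0\|_*\lesssim L\mu_2^2+L^2e^{-\beta(2\Delta+\delta)}+L^2\mu_2\mu_3+L^3\mu_4^2\lesssim e^{-\beta\delta}+e^{-2\beta\Delta/5}.
\]
At the endpoints, $\|\cN(c_s)\|_*\lesssim L\mu_2^2\approx0$. Hence $\|\tau_t(\Gamma(f))-\Gamma(w_{l,t})\|_*\approx0$.

The contractions $\sigma_l$ and $\Gamma(f)$ are functions of the occupation numbers, and $|\sigma_l-\Gamma(f)|\le\sum_x|s_l(x)-f(x)|\,a_x^*a_x$. Lemma~\ref{lem:apriori}(a) with $E=\Delta-\theta/2$ gives
\[
\|(\sigma_l-\Gamma(f))\Omega\|^2\le C\ell e^{-\beta(\Delta-\theta/2)}\approx0 .
\]
So $A=\tau_t(\sigma_l)$ satisfies $\|A-\Gamma(w_{l,t})\|_*\approx0$.

The unitary $A'=JAJ$ belongs to the commutant, and $A'\Omega\approx A\Omega$ by Lemma~\ref{lem:slow}. Therefore
\[
\langle A\Omega,\Gamma(w_{l,t})\Omega\rangle\approx\langle A'\Omega,\Gamma(w_{l,t})\Omega\rangle\approx\langle A'\Omega,A\Omega\rangle\approx1 .
\]
Both $A\Omega$ and $\Gamma(w_{l,t})\Omega$ have norm at most one, and the claim follows.
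\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

Let $\hat\phi(E)=\int\phi(s)e^{\ic sE}ds$. Then $\hat\phi(\cL)=\hat\phi(\cL)\Pi$ and $|\hat\phi(E)-1|\le C|E|$. By Lemma~\ref{lem:slow},
\[
\alpha(\bar\sigma_l(t))\Omega=e^{\ic t\cL}\hat\phi(\cL)\alpha(\sigma_l)\Omega\approx m\,\tau_t(\sigma_l)\Omega .
\]
Put $A'_j=J\tau_{t_j}(\sigma_{l_j})J$. By Lemma~\ref{lem:slow} and Proposition~\ref{prop:dyn},
\[
\alpha(\bar\sigma_{l_j}(t_j))\Omega\approx mA_j'\Omega,\qquad\Gamma(w_j)\Omega\approx A'_j\Omega .
\]
All these operators are uniformly bounded, and the $A'_j$ commute with $\cB$. Replacing the factors one at a time, starting from the right, we obtain
\[
\alpha\big(\bar\sigma_{l_1}(t_1)\cdots\bar\sigma_{l_{2n}}(t_{2n})\big)\Omega\approx m^{2n}A'_{2n}\cdots A'_1\Omega\approx m^{2n}\Gamma(w_1)\cdots\Gamma(w_{2n})\Omega .
\]
Take the inner product with $\Omega$ and apply Proposition~\ref{prop:static}. This proves Theorem~\ref{thm2}, with any sufficiently small $c\le\theta$.

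The measure $\nu_\beta$ is the spectral measure of $\cL$ in the vector $\alpha(\sigma_0)\Omega$. By Lemma~\ref{lem:slow} and Propositions~\ref{prop:dyn} and~\ref{prop:static},
\begin{align*}
\int_{|E|\le\Delta_0}e^{-\ic Et}d\nu_\beta(E)&\approx m^2\langle\tau_t(\sigma_0)\Omega,\sigma_0\Omega\rangle\\
&\approx m^2\exp\Big[-\frac{|t|}\pi\int_{-\pi}^\pi e^{-\beta\epsilon(k)}|\epsilon'(k)|\,dk\Big].
\end{align*}
The function $\epsilon$ is monotone on each side of $k_0$ in a neighborhood of $k_0$, and it is bounded away from $\Delta$ elsewhere. So the last integral equals $2\beta^{-1}e^{-\beta\Delta}(1+\O(e^{-c\beta}))$. This gives the first claim of Theorem~\ref{thm1}.

In the second claim, the frequencies $|E|>\Delta_0$ contribute at most $\sup_{|E|>\Delta_0}|\hat\psi(Et_\beta)|$, which tends to zero by the Riemann--Lebesgue lemma. The remaining part converges by the first claim and dominated convergence. \qed

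\end{document}
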